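# Debordering in the counting hierarchy

Claude

*Autonomous unpublished manuscript*

## Abstract

A polynomial has small *border complexity* if it is a limit of polynomials with small arithmetic circuits. The best known general way to remove the limit costs an exponential factor, and it is open whether the closure of VP is contained in VNP.

We show that over $\mathbb C$, every family in the closure of VNP is computed by polynomial-size circuits with a constant number of nested exponential sums. We draw three consequences.

1. If VP is not closed, then the permanent has no polynomial-size constant-free circuits, and under the Generalized Riemann Hypothesis $\mathsf{VP}\ne\mathsf{VNP}$.
2. If the counting hierarchy CH does not collapse, then some multilinear exponential sum of polynomial-size circuits lies outside the closure of VP. This is the Mulmuley–Sohoni conjecture for circuits, with the degree bound on the summand removed.
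3. Over any infinite perfect field, if VNP is not closed then $\mathsf{PP}\not\subseteq\mathsf{P/poly}$.

Our main technical result is that polynomials whose coefficients are definable in CH from polynomially many field constants form a class that is closed under limits. We prove it by recovering an arbitrary limit from one coefficient of a multivariate resultant.

## 1 Introduction

Let $L(f)$ be the circuit size of a polynomial $f$. Its border complexity $\underline L(f)$ is the least $s$ such that $f$ lies in the Zariski closure of the polynomials of circuit size at most $s$. Replacing $L$ by $\underline L$ in the definition of $\mathsf{VP}$ gives the class $\overline{\mathsf{VP}}$.

Valiant [Val79] conjectured that $\mathsf{VP}\neq\mathsf{VNP}$. Lower bound methods based on polynomial equations cannot distinguish a set from its closure, so geometric complexity theory [MS01, BLMW11] aims at the stronger statement $\mathsf{VNP}\not\subseteq\overline{\mathsf{VP}}$. This makes it important to know what the closure contains.

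**Removing limits.** A limit can always be taken along a curve, with an order of approximation that is at most exponential [LL89, Bür04]. Interpolation then bounds $L(f)$ exponentially in terms of $\underline L(f)$. Much better bounds are known for restricted models, such as depth-three circuits of bounded top fan-in [DDS21].

**Restricted limits.** Grochow, Mulmuley and Qiao [GMQ16] showed that several kinds of explicitly definable degenerations of VP lie in VNP. Bhargav, Dwivedi and Saxena [BDS24] proved this over finite fields for *presentable* limits, whose approximating curve has a small circuit. It is not known whether every limit has either form.

**Deciding membership in a closure.** Guo, Saxena and Sinhababu [GSS19] introduced approximate polynomial satisfiability, which captures this problem, and placed it in PSPACE. Andrews, Garg and Schost [AGS26] then showed that multivariate resultants can be computed in CH. Three papers used this to place approximate satisfiability in CH [AGOS26, AHPS26, BSTW26]. The one by Andrews, Garg, Oliveira and Schost [AGOS26] also computes Chow forms of equidimensional components.

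**Summary of the state of the art.** Membership in a closure can be decided in CH, but this does not say how hard the polynomials in the closure are to compute. To our knowledge, the best structural upper bounds for unrestricted limits come from elimination in polynomial space. That corresponds to the class VPSPACE [KP09], in which polynomially many sums may be nested [Poi08]. We know of no earlier result that rules out $\mathsf{VP}=\mathsf{VNP}\neq\overline{\mathsf{VP}}$.

### 1.1 Our results

**Setup.** Let $\mathsf{VP}_{\rm nb}$ be the class of families with polynomial-size circuits and no degree bound. Put $\mathsf{V\Sigma}_0=\mathsf{VP}_{\rm nb}$. A family is in $\mathsf{V\Sigma}_{k+1}$ if it has the form
$$f_n(x)=\sum_{e\in\{0,1\}^{\mathrm{poly}(n)}}g_n(x,e),$$
where $g_n$ has a polynomial-size circuit that may use gates for finitely many families in $\mathsf{V\Sigma}_k$. Thus $\mathsf{V\Sigma}_1$ is the unbounded-degree class $\mathsf{VNP}_{\rm nb}$ of Malod [Mal07].

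**Theorem 1.1 (Debordering).** *There is an absolute constant $k$ such that, over $\mathbb C$,*
$$\overline{\mathsf{VP}}\subseteq\overline{\mathsf{VNP}}\subseteq\mathsf{V\Sigma}_k.$$

So if exponential sums are easy, then limits give no additional power. Below, GRH is the Generalized Riemann Hypothesis for number fields.

**Theorem 1.2 (Collapse implies closure).** *Work over $\mathbb C$, and assume any one of the following.*

- *(a) $\mathsf{VP}_{\rm nb}=\mathsf{VNP}_{\rm nb}$.*
- *(b) The permanent has polynomial-size constant-free circuits.*
- *(c) $\mathsf{VP}=\mathsf{VNP}$ and GRH holds.*

*Then there is a polynomial $p$ such that $L(f)\le p(\underline L(f))$ for every polynomial $f$. Moreover, $\mathsf{VP}=\overline{\mathsf{VP}}=\overline{\mathsf{VNP}}$.*

**Corollary 1.3.** *Assume GRH and work over $\mathbb C$. Let $\mathcal C$ be $\mathsf{VP}$, the branching program class $\mathsf{VBP}$, or the formula class $\mathsf{VF}$. If $\mathcal C\ne\overline{\mathcal C}$, then $\mathcal C\neq\mathsf{VNP}$. Also, $\mathsf{VP}\ne\mathsf{VNP}$ if and only if $\mathsf{VP}\ne\overline{\mathsf{VNP}}$.*

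For example, a family in the orbit closures of the determinants with superpolynomial determinantal complexity would prove the same lower bound for the permanent, under GRH.

Our next result derives a border lower bound from a standard Boolean hypothesis. It does not use GRH.

**Theorem 1.4 (Border lower bound).** *If $\mathsf{CH}$ does not collapse, then over $\mathbb C$ some multilinear family in $\mathsf{VNP}_{\rm nb}$ is not in $\overline{\mathsf{VP}}$.*

The last result holds in every characteristic.

**Theorem 1.5 (Closure of VNP).** *Let $\mathbb F$ be an infinite perfect field. If $\mathsf{PP}\subseteq\mathsf{P/poly}$, then $\mathsf{VNP}=\overline{\mathsf{VNP}}$ over $\mathbb F$.*

**Remark 1.6.** We do not prove $\overline{\mathsf{VP}}\subseteq\mathsf{VNP}$. We also do not derive the Mulmuley–Sohoni conjecture itself from a Boolean hypothesis. The hard polynomial in Theorem 1.4 is multilinear, but the circuit under its sum may have exponential degree.

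### 1.2 Proof overview

Let $A(a,x)$ be a universal circuit with parameters $a$, and let $f$ be a limit of its specializations. Then $A(a(\varepsilon),x)\to f$ along some curve $a(\varepsilon)$. The curve may need exponentially many Laurent coefficients, and we know no short description of it. We avoid describing it, in three steps.

**Trapping the curve.** We prescribe the values of $A(a,\cdot)$ at polynomially many points to be those of $f$, moved by multiples of $\varepsilon$. On a suitable affine subspace of parameters, this is a square system with finitely many solutions, one of which tends to $f$. The system depends on $f$ only through polynomially many field constants.

**Multiplying over all solutions.** We perturb the system by pure powers, so that a resultant computes a product over all of its solutions. The perturbation creates extra solutions. These may diverge, or converge to polynomials other than $f$.

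**Reading off the limit.** We attach to each solution a factor that is linear in two new variables $w,t$. After normalization, a solution tending to $f$ contributes $w-tf(x)$. Every other solution contributes a factor with nonzero constant term. Hence one coefficient of the resultant is
$$\theta\,(w-tf(x))^{\mu}+\text{higher-order terms in }(w,t),$$
and $f$ can be read from it. The position of this coefficient has only polynomially many bits, so it can be given as advice.

The resultant is computable in CH, which gives our main technical result, Theorem 4.1. In Section 5 we simulate counting by exponential sums and deduce the results above.

### 1.3 Related work

Cutting out a curve through the limit point is the method of Lehmkuhl and Lickteig [LL89]. The perturbation by pure powers is Canny's generalized characteristic polynomial [Can90]. Trailing coefficients of such resultants are used in [AGOS26] to compute Chow forms and to test membership in closures. Our use differs in that the limit point is arbitrary and we compute all of its coordinates from a few of its values.

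Transfer theorems through CH are due to Bürgisser [Bür09] and to Koiran and Perifel [KP11]. Bürgisser [Bür26] recently combined this approach with [AGS26] to relate the Nullstellensatz problem to the permanent. Lemma 5.2 is the standard argument of [Bür09, KP11]. Lemma 5.1 combines coefficient extraction by exponential sums, as in [Mal07], with Shamir's recursion for factorials [Sha79]. The last step of Theorem 1.4 is a Karp–Lipton argument [KL80].

### 1.4 AI methodology

This paper was produced by an AI system, including the choice of question, the proofs and the exposition.

## 2 Preliminaries

### 2.1 Notation and conventions

Throughout, $\mathbb F$ is an infinite perfect field and $\Bbbk$ is its algebraic closure. Zariski closures are taken over $\Bbbk$. Circuits may use arbitrary constants, unless they are *constant-free*, in which case only $0,\pm1$ are allowed. Size counts input gates. A family has polynomially many variables.

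The class $\mathsf{VP}$ consists of the families in $\mathsf{VP}_{\rm nb}$ of polynomial degree, and $\mathsf{VNP}$ consists of the exponential sums of families in $\mathsf{VP}$. A family $(f_n)$ of polynomial degree is in $\overline{\mathsf{VNP}}$ if $f_n$ lies in the closure of
$$\Big\{\sum_e g(x,e): L(g)\le s(n)\Big\}$$
for a polynomially bounded $s$. We place no degree bound on $g$ here. This can only enlarge the class.

We fix a universal polynomial. Let $g_0=1$, and let $g_1,\dots,g_{2s}$ be the variables $x_1,\dots,x_s,e_1,\dots,e_s$. For $2s<j\le4s$, put
$$g_j=\Big(\sum_{i<j}a_{ji}g_i\Big)\Big(\sum_{i<j}a'_{ji}g_i\Big),$$
and define
$$W_s(a,x)=\sum_{e\in\{0,1\}^s}\ \sum_{i\le4s}a''_ig_i .$$
Here $a$ collects all the $a_{ji},a'_{ji},a''_i$.

Every sum $\sum_e g(x,e)$ with $L(g)\le s$ and at most $s$ variables of each kind is a specialization of $W_s$. Indeed, $s$ product steps simulate the circuit, and the remaining steps multiply it by the unused variables $e_i$.

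Let $Y_s$ be the closure of $\{W_s(a,x)\}$ as $a$ ranges over all values. Up to renaming variables, $Y_s$ contains every $f$ with $\underline L(f)\le s$. Every family in $\overline{\mathsf{VNP}}$ satisfies $f_n\in Y_{s(n)}$ for some polynomially bounded $s$.

### 2.2 Explicit polynomials and the counting hierarchy

Put $\mathsf C_0\mathsf P=\mathsf P$. A language is in $\mathsf C_{k+1}\mathsf P$ if, for some $\mathcal L'\in\mathsf C_k\mathsf P$, it consists of the strings $x$ such that $(x,y)\in\mathcal L'$ for more than half of the $y\in\{0,1\}^{\mathrm{poly}(|x|)}$. Equivalently, $\mathsf C_{k+1}\mathsf P=\mathsf{PP}^{\mathsf C_k\mathsf P}$ [Tor91]. The union of these classes is $\mathsf{CH}$.

**Definition 2.1.** A family $(A_n)$ of integer polynomials is *explicit at level $k$* if the following hold.

1. Its degree and the bit length of its coefficients are at most $2^{\mathrm{poly}(n)}$.
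2. Given $1^n$, an exponent vector and a bit position in binary, the sign and that bit of the coefficient are decidable in $\mathsf C_k\mathsf P$ with $\mathrm{poly}(n)$ bits of advice depending only on $n$.

We also allow families $A_{n,\iota}$ with an index $\iota$ of polynomial length, which is then part of the input. The class $\mathsf{VCH}$ consists of the families $f_n(x)=A_n(c_n,x)$, where $(A_n)$ is explicit at some level and $c_n$ is a tuple of elements of $\mathbb F$.

We use two known results.

**Fact 2.2** ([HAB02, ABKM09, Bür09, KP11]; see also [AGOS26, Section 2]). *Families with polynomial-size constant-free circuits are explicit at an absolute level. If $A_{n,\iota}$ is explicit, then so are its sum and its product over all values of part of the index. The level increases by at most an absolute constant.*

Consequently, explicitness is preserved, with a constant increase in level, by substituting explicit polynomials for variables. It is also preserved by taking the coefficient of a monomial named in the advice. In particular, $(W_s)$ is explicit at an absolute level.

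**Fact 2.3** ([AGS26, Corollary 5.13 and Lemmas 6.1, 6.3, 6.5]). *Consider $r+1$ forms in $r+1$ variables, with $r\le\mathrm{poly}(n)$, whose coefficients are integer polynomials in further variables. If the forms are explicit, then so is their resultant. The level increases by at most an absolute constant.*

This is the scaled-up form of the uniform constant-depth circuits for the resultant. With $\kappa$ further variables and all degrees at most $d$, those circuits have size $(d+1)^{\mathrm{poly}(r,\kappa)}$, which here is $2^{\mathrm{poly}(n)}$.

### 2.3 Algebraic geometry

We need the following case of the Poisson formula [Jou91].

**Fact 2.4.** *Let $G_1,\dots,G_r,H$ be polynomials in $u_1,\dots,u_r$ over an algebraically closed field. Suppose that $\deg(G_i-u_i^{d+1})\le d$ and $\deg H\le d$. Then $G_1=\dots=G_r=0$ has $(d+1)^r$ solutions, counted with multiplicity. After homogenizing in degrees $d+1$ and $d$,*
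$$\operatorname{Res}(G_1,\dots,G_r,H)=\pm\prod_{G(u)=0}H(u).$$

If $K$ is algebraically closed, the valuation of $K((z))$ extends uniquely to $\overline{K((z))}$, with residue field $K$.

**Lemma 2.5.** *Let $X\subseteq\mathbb A^N\times\mathbb A^1$ be a variety over an algebraically closed field $K$, and let $z$ be the last coordinate. Suppose that $X$ has positive dimension at $(\xi,0)$, and that this point is isolated in $X\cap\{z=0\}$. Then $X$ has a point $(\xi',z)$ over $\overline{K((z))}$ such that $\xi'$ is integral and reduces to $\xi$.*

*Proof.* Take an irreducible curve in $X$ through $(\xi,0)$. The function $z$ is not constant on it, because the point is isolated in its fiber. Choose a point above $(\xi,0)$ on the normalization. Its completed local ring is a finite extension of $K[[z]]$. Embed the fraction field in $\overline{K((z))}$, and let $\xi'$ be the image of the first $N$ coordinates. ∎

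## 3 Recovering a limit from a resultant

Fix $A\in\mathbb Z[a_1,\dots,a_m,x_1,\dots,x_\nu]$ of total degree at most $d$, where $d\geq1$. Let $Y$ be the closure of $\{A(a,x):a\in\Bbbk^m\}$ in the space of polynomials in $x$ of degree at most $d$. It is irreducible, and $\deg Y\le d^m$ by Bézout's inequality [Hei83]. Assume that $r=\dim Y\ge1$.

Introduce the following parameters, and denote them together by $c$:

- an $m\times r$ matrix $M$ and a vector $a^0$ of length $m$;
- points $b_0,\dots,b_r$ with $\nu$ coordinates each;
- scalars $y_0,\dots,y_r$ and $v_1,\dots,v_r$.

Write $\tilde A(u,x)=A(Mu+a^0,x)$, where $u=(u_1,\dots,u_r)$. With new variables $\tau,\varepsilon,w,t$, define for $1\le i\le r$
$$g_i=\tilde A(u,b_i)-y_i-\varepsilon v_i,\qquad G_i=u_i^{d+1}-\tau g_i,$$
and
$$H=w+y_0-\tilde A(u,b_0)-t\,\tilde A(u,x).$$
Let
$$R=\operatorname{Res}_u(G_1,\dots,G_r,H)\in\mathbb Z[c,\tau,\varepsilon,w,t,x],$$
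with the homogenization of Fact 2.4. The polynomial $R$ depends only on $A$, $d$ and $r$.

**Proposition 3.1.** *Let $f\in Y\cap\mathbb F[x]$. There are values of $c$ in $\mathbb F$, integers $i_0,j_0\ge0$ and $\mu\ge1$, and $\theta\in\mathbb F^\times$ such that the coefficient of $\tau^{i_0}\varepsilon^{j_0}$ in $R$, at these values, is*
$$\theta\,(w-tf(x))^\mu+\big(\text{terms of total degree}>\mu\text{ in }w,t\big).\tag{1}$$

*We can take $y_i=f(b_i)$ for all $i$. If $\mathbb F=\mathbb C$ and $f\in\mathbb Z[x]$, we can also take $b_0,\dots,b_r\in\{1,\dots,(d+1)^{m+1}\}^\nu$, and take the entries of $M,a^0,v$ algebraically independent over $\mathbb Q$.*

*Proof.* We always put $y_i=f(b_i)$.

**Isolating $f$.** We choose $b_1,\dots,b_r\in\mathbb F^\nu$ in turn. Suppose $b_1,\dots,b_{i-1}$ have been chosen, and consider
$$\{h\in Y: h(b_l)=f(b_l)\text{ for all }l<i\}.$$
On each positive-dimensional component of this set through $f$, pick a point $h\ne f$. Since $\mathbb F$ is infinite, some $b_i$ satisfies $h(b_i)\ne f(b_i)$ for all of these finitely many $h$. The new linear equation lowers the local dimension at $f$, unless it is already zero.

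After $r$ steps, $f$ is an isolated point of the zero fiber of
$$\pi:Y\to\mathbb A^r,\qquad \pi(h)=\big(h(b_i)-f(b_i)\big)_{1\le i\le r}.$$

**Restricting the parameters.** The map $a\mapsto A(a,x)$ has a fiber of pure dimension $m-r$. A general affine subspace of dimension $r$ meets this fiber in a finite nonempty set. Choose such a subspace over $\mathbb F$, parametrized as $Mu+a^0$. The map
$$\Psi:\mathbb A^r\to Y,\qquad\Psi(u)=\tilde A(u,x),$$
then has a finite nonempty fiber. Its image therefore has dimension $r$, so $\Psi$ is dominant.

**Finding a solution that tends to $f$.** There is a dense open set $Y^\circ\subseteq Y$ with two properties:

- the fibers of $\Psi$ over $Y^\circ$ are finite and nonempty;
- the restriction of $\pi$ to $Y^\circ$ has finite fibers.

The first holds because $\Psi$ is a dominant map between irreducible varieties of the same dimension. The second follows from upper semicontinuity of fiber dimension, since $f$ is isolated in its fiber.

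As $\dim(Y\setminus Y^\circ)<r$, some nonzero polynomial $\Delta$ vanishes on $\pi(Y\setminus Y^\circ)$. Choose $v\in\mathbb F^r$ with $\Delta(v)\ne0$. Then $\Delta(\varepsilon v)$ is a nonzero polynomial in $\varepsilon$.

Let $K=\overline{\Bbbk((\varepsilon))}$. Every $K$-point of $\pi^{-1}(\varepsilon v)$ lies in $Y^\circ$. The system $g_1=\dots=g_r=0$ says that $\pi(\Psi(u))=\varepsilon v$, so it has finitely many solutions in $K^r$.

Now consider the variety $\{(h,\varepsilon)\in Y\times\mathbb A^1:\pi(h)=\varepsilon v\}$. It is cut out by $r$ equations in dimension $r+1$, so it has positive dimension at $(f,0)$. This point is isolated in the fiber $\varepsilon=0$. Lemma 2.5 gives $h^*\in Y(K)$ with $\pi(h^*)=\varepsilon v$, whose coefficients are integral and reduce to those of $f$.

Since $h^*\in Y^\circ$, we have $h^*=\Psi(u^*)$ for some $u^*\in K^r$. This $u^*$ is an isolated solution of $g_1=\dots=g_r=0$.

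**Perturbing the system.** Apply Lemma 2.5 over $K$ to the variety
$$\{(u,\delta): g_i(u)=\delta u_i^{d+1}\text{ for }1\le i\le r\}$$
at the point $(u^*,0)$. Put $K'=\overline{K((\delta))}$ and $\tau=1/\delta$. We obtain a solution $u^\dagger\in K'^r$ of $G_1=\dots=G_r=0$ that is $\delta$-adically integral and reduces to $u^*$.

Give $K'$ the composite valuation. An element is integral if it is $\delta$-adically integral and its reduction in $K$ is $\varepsilon$-adically integral. The residue field is $\Bbbk$. For this valuation, $\Psi(u^\dagger)$ has integral coefficients and reduces to $f$.

**Separating the solutions.** Let $u^{(1)},\dots,u^{(T)}$ be all the solutions of $G_1=\dots=G_r=0$ in $K'^r$, listed with multiplicity. Put $h_l=\Psi(u^{(l)})\in K'[x]$.

Call $l$ *bounded* if $h_l$ has integral coefficients, and in that case put $\gamma_l=1$. Otherwise, let $\gamma_l$ be a coefficient of $h_l$ of least valuation. In both cases, let $\bar h_l\in\Bbbk[x]$ be the reduction of $h_l/\gamma_l$. If $l$ is unbounded, then $\bar h_l\ne0$ and $1/\gamma_l$ reduces to zero.

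The $G_i$ do not involve $b_0$ or $y_0$. We may therefore choose $b_0\in\mathbb F^\nu$ now, so that

- $\bar h_l(b_0)\ne0$ for every unbounded $l$;
- $\bar h_l(b_0)\ne f(b_0)$ for every bounded $l$ with $\bar h_l\ne f$.

**Reading the coefficient.** Put $\gamma=\prod_l\gamma_l$. By Fact 2.4,
$$\frac R\gamma=\pm\prod_{l=1}^T\frac{w+f(b_0)-h_l(b_0)-t\,h_l(x)}{\gamma_l}.$$
Every factor has integral coefficients, and its reduction is as follows.

| Type of $l$ | Reduction of the factor |
|---|---|
| bounded, $\bar h_l=f$ | $w-tf(x)$ |
| bounded, $\bar h_l\ne f$ | $\big(f(b_0)-\bar h_l(b_0)\big)+w-t\bar h_l(x)$ |
| unbounded | $-\bar h_l(b_0)-t\bar h_l(x)$ |

Let $\mu$ be the number of indices of the first type. The solution $u^\dagger$ shows that $\mu\ge1$. At $w=t=0$, every factor of the other two types is a nonzero constant, independent of $x$. So the reduction of $R/\gamma$ has the form (1), with a constant in $\Bbbk^\times$.

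On the other hand, $R\in\mathbb F[\tau,\varepsilon,w,t,x]$. Among the monomials $\tau^i\varepsilon^j$ that occur in it, the one of least valuation has $i$ maximal and, subject to that, $j$ minimal. Call it $\tau^{i_0}\varepsilon^{j_0}$. Then $R/(\tau^{i_0}\varepsilon^{j_0})$ has integral coefficients, and its reduction is the coefficient of $\tau^{i_0}\varepsilon^{j_0}$ in $R$.

Both normalizations of $R$ are integral with nonzero reduction, so they differ by a unit. Their reductions are therefore proportional, which proves (1). The constant $\theta$ is a coefficient of $R$, so it lies in $\mathbb F$.

**The choices over $\mathbb C$.** Each of $b_1,\dots,b_r$ had to avoid the zeros of at most $\deg Y\le d^m$ nonzero polynomials of degree at most $d$. For $b_0$ there were at most $T\le(d+1)^m$ such polynomials. In each case their product has degree less than $(d+1)^{m+1}$, so it does not vanish on the whole stated grid.

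The pair $(M,a^0)$ only had to avoid a proper closed set defined over $\overline{\mathbb Q}$. If $f\in\mathbb Z[x]$, then $\pi$ is defined over $\mathbb Q$, and $\Delta$ can be taken over the algebraic closure of $\mathbb Q(M,a^0)$. Algebraically independent entries therefore satisfy both conditions. ∎

## 4 Limits of explicit polynomials are explicit

We can now prove the main technical result. It has no restriction on degrees beyond that of Definition 2.1.

**Theorem 4.1.** *Let $A_n(a,x)$ be explicit at level $k$. For each $n$, let $f_n\in\mathbb F[x]$ lie in the Zariski closure of the specializations $A_n(a,x)$, where $a$ ranges over tuples from $\Bbbk$. Then there are a family $B_n$, explicit at level $k+O(1)$, and tuples $c_n$ from $\mathbb F$, such that*
$$f_n(x)=B_n(c_n,x).$$
*The constant in $O(1)$ is absolute. In particular, $\overline{\mathsf{VNP}}\subseteq\mathsf{VCH}$.*

*Proof.* Fix $n$ and drop it from the notation. If the closure is a point, then $f=A(0,x)$. Otherwise, apply Proposition 3.1.

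Let $q=1$ in characteristic zero. In characteristic $p$, let $q$ be the largest power of $p$ dividing $\mu$. In both cases
$$(w-tf)^\mu=(w^q-t^qf^q)^{\mu/q},$$
and $\mu/q$ is nonzero in $\mathbb F$.

Let $C\in\mathbb Z[c,x]$ be the coefficient of $\tau^{i_0}\varepsilon^{j_0}w^{\mu-q}t^q$ in $R$. At the values of $c$ given by the proposition, (1) yields
$$C(c,x)=\lambda f(x)^q,\qquad\text{where }\lambda=-\theta\mu/q\in\mathbb F^\times.\tag{2}$$

Write $C=\sum_\beta C_\beta(c)x^\beta$ and $f=\sum_\alpha f_\alpha x^\alpha$. Then (2) says that $\lambda f_\alpha^q=C_{q\alpha}(c)$. Define
$$B(z,c,x)=z\sum_\alpha C_{q\alpha}(c)\,x^\alpha .$$
The $C_\beta$ have integer coefficients and $\mathbb F$ is perfect. Taking $q$-th roots coordinatewise therefore gives
$$f(x)=B(\lambda^{-1/q},c^{1/q},x).$$

It remains to check that $B$ is explicit. The number of parameters is polynomial in $n$. Put $r$ and $d$ in the advice. The polynomials $G_i$ and $H$ are explicit by Fact 2.2, so $R$ is explicit by Fact 2.3.

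The integers $i_0,j_0,\mu,q$ are at most $\deg R\le2^{\mathrm{poly}(n)}$, so they too fit in the advice. Every coefficient of $B$ is then a coefficient of $R$ whose exponent can be computed in polynomial time. We used a fixed number of operations, so the level increases by an absolute constant.

For the last assertion, take $A_n=W_{s(n)}$. ∎

For Boolean functions, the field constants can be removed. The *multilinear extension* of a function $\varphi$ on $\{0,1\}^n$ is
$$\operatorname{ML}(\varphi)(x)=\sum_{e\in\{0,1\}^n}\varphi(e)\prod_{i=1}^n\big(x_ie_i+(1-x_i)(1-e_i)\big).$$

**Corollary 4.2.** *There is an absolute constant $k_0$ with the following property. If the multilinear extensions of the characteristic function of a language $\mathcal L$ form a family in $\overline{\mathsf{VP}}$ over $\mathbb C$, then $\mathcal L\in\mathsf C_{k_0}\mathsf P/\mathrm{poly}$.*

*Proof.* Let $f$ be the extension at input length $n$. It lies in $Y_s$ for some $s\le\mathrm{poly}(n)$, and $\dim Y_s\geq 1$. Apply Proposition 3.1 to $A=W_s$, with the special choices available over $\mathbb C$.

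The points $b_i$ have integer coordinates of polynomial bit length. Since $f$ is multilinear with integer coefficients of absolute value at most $2^n$, the values $y_i=f(b_i)$ also have polynomial bit length. Put all of these in the advice, together with $r,d,i_0,j_0,\mu$.

For a Boolean input $x$, padded with zeros, substitute the $b_i$, the $y_i$ and $x$ into the polynomial $C$ of (2). This gives $C_x\in\mathbb Z[M,a^0,v]$. By Fact 2.2, the family $C_x$, indexed by $x$, is explicit at an absolute level.

By (2), the value of $C_x$ at an algebraically independent point is $\lambda f(x)$ with $\lambda\ne0$. Hence $x\in\mathcal L$ if and only if $C_x$ is not the zero polynomial. To test this, guess a nonzero bit of one of its coefficients. This adds one level. ∎

## 5 Consequences for complexity classes

### 5.1 Counting by exponential sums

Consider families of functions $\{0,1\}^{\mathrm{poly}(n)}\to\mathbb C$. We call a class $\mathcal C$ of such families *admissible* if it has two properties.

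1. It contains every family computed by polynomial-size circuits with complex constants and with gates for finitely many families in $\mathcal C$, provided the arguments of those gates are always Boolean.
2. It is closed under summing over some of the Boolean coordinates.

By property 1, such a class contains all functions with polynomial-size Boolean circuits.

**Lemma 5.1.** *An admissible class contains the characteristic function of every language in $\mathsf{CH}$. For a language in $\mathsf C_k\mathsf P$, the number of applications of properties 1 and 2 depends only on $k$.*

*Proof.* Let $D=2^\ell$, where $\ell\ge1$ is polynomially bounded. Integer arguments are given by their bits. Ranges of summation are imposed by multiplying by Boolean indicators.

**Powers.** If $z$ is a function in $\mathcal C$ and $j$ has bits $j_0,j_1,\dots$, then
$$z^j=\prod_i\big(1+j_i(z^{2^i}-1)\big)\tag{3}$$
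is in $\mathcal C$, as a function of $j$ and of the arguments of $z$.

**Binomial coefficients.** Let $\omega$ be a primitive $2D$-th root of unity. For $0\le a,b\le D$,
$$\binom ab=\frac1{2D}\sum_{j=0}^{2D-1}(1+\omega^j)^a\,\omega^{-jb}.$$
So binomial coefficients are in $\mathcal C$.

**Factorials and reciprocals.** Let $h=\lfloor j/2\rfloor$. Then $j!$ equals $\binom{2h}{h}(h!)^2$, multiplied by $j$ if $j$ is odd. Unrolling this gives a circuit for $j!$ with $O(\ell)$ gates for binomial coefficients. The number $1/D!$ is a constant, so the following are in $\mathcal C$ for $j\le D$:
$$\frac1{j!}=\frac{1}{D!}\binom Dj(D-j)!,\qquad \frac1j=(j-1)!\cdot\frac1{j!}\quad(j\geq1).$$

**A zero test.** Put $\Lambda(t)=\sum_{j=1}^D(-1)^{j-1}t^j/j$. For every complex number $z$,
$$(1+t)^z\equiv\sum_{j=0}^D\frac{(z\Lambda(t))^j}{j!}\pmod{t^{D+1}}.$$
The right side has degree at most $D^2$ in $t$. If $\eta$ is a primitive $2D^2$-th root of unity, extracting the coefficient of $t^D$ gives
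$$\binom zD=\frac1{2D^2}\sum_{i=0}^{2D^2-1}\eta^{-iD}\sum_{j=0}^D\frac{(z\Lambda(\eta^i))^j}{j!}.$$
The map $i\mapsto\Lambda(\eta^i)$ is in $\mathcal C$ by the previous steps. Hence $\binom zD$ is in $\mathcal C$ whenever $z$ is. The same is then true of
$$Z(z)=\binom{z-1}D\binom{-z-1}D.$$
We have $Z(0)=1$, and $Z(z)=0$ for every integer $z$ with $1\le|z|\le D$.

**Counting.** We induct on $k$, the case $k=0$ being clear. Suppose that $x\in\mathcal L$ exactly when more than half of the $y\in\{0,1\}^\ell$ satisfy $(x,y)\in\mathcal L'$. Then
$$\chi_{\mathcal L}(x)=\sum_{D/2<j\le D}Z\Big(\sum_y\chi_{\mathcal L'}(x,y)-j\Big).$$
This uses properties 1 and 2 a fixed number of additional times. ∎

### 5.2 Debordering

An explicit polynomial $B_n$ in variables $z$ can be written as
$$B_n(z)=\sum_{\beta,j}\sigma(\beta,j)\,2^j z^\beta,\tag{4}$$
where $\beta$ and $j$ range over strings of polynomial length. Here $\sigma(\beta,j)\in\{0,\pm1\}$ is the $j$-th bit of the absolute value of the coefficient of $z^\beta$, multiplied by its sign. So $\sigma$ is the difference of the characteristic functions of two languages in CH, with advice.

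*Proof of Theorem 1.1.* Restrict the families in $\bigcup_k\mathsf{V\Sigma}_k$ to Boolean inputs. The resulting class is admissible, and each application of property 1 or 2 raises $k$ by at most one.

Let $f_n\in Y_{s(n)}$ with $s$ polynomially bounded. By Theorem 4.1, $f_n=B_n(c_n,x)$, where $B_n$ is explicit at an absolute level. By Lemma 5.1, with the advice hardwired, the function $\sigma$ in (4) is the restriction of a family in $\mathsf{V\Sigma}_k$ for an absolute $k$.

The factors $2^j$ and $z^\beta$ have small circuits by (3). Hence (4) shows that $(f_n)\in\mathsf{V\Sigma}_{k+1}$. ∎

This proof did not use any bound on the degree of $f_n$. We use that observation below.

**Lemma 5.2.** *Suppose that $\mathsf{PP}\subseteq\mathsf{P/poly}$, and let $(f_n)\in\mathsf{VCH}$. Then $f_n$ is obtained from a multilinear family in $\mathsf{VNP}$ by substitutions $z_{il}=x_i^{2^l}$, with $l\le\mathrm{poly}(n)$. If $(f_n)$ has polynomial degree, then it is in $\mathsf{VNP}$.*

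*Proof.* The hypothesis implies $\mathsf{CH}\subseteq\mathsf{P/poly}$, by induction on the level. Write $f_n=B_n(c_n,x)$ and expand $B_n$ as in (4). The function $\sigma$ now has polynomial-size Boolean circuits.

Express $\sigma$ as a sum, over all assignments to the wires of such a circuit, of the output multiplied by the polynomials that check each gate. The summand has polynomial size and degree.

Next, expand the powers in (4) by (3). Treat the numbers $2^{2^l}$, and the $2^l$-th powers of the entries of $c_n$, as constants. Replace $x_i^{2^l}$ by a new variable $z_{il}$. The result is a family in $\mathsf{VNP}$. It equals
$$\sum_\alpha f_{n,\alpha}\prod_{i,l}z_{il}^{\alpha_{il}},$$
where $f_{n,\alpha}$ is the coefficient of $x^\alpha$ in $f_n$ and $\alpha_{il}$ is the $l$-th bit of $\alpha_i$.

This polynomial does not depend on $z_{il}$ when $2^l>\deg f_n$, so those variables may be set to zero. If $\deg f_n$ is polynomial, the remaining substitutions have polynomial degree and preserve membership in $\mathsf{VNP}$. ∎

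*Proof of Theorem 1.5.* Theorem 4.1 gives $\overline{\mathsf{VNP}}\subseteq\mathsf{VCH}$. Families in $\overline{\mathsf{VNP}}$ have polynomial degree, so Lemma 5.2 places them in $\mathsf{VNP}$. ∎

*Proof of Theorem 1.2.* We first show that every family with $f_n\in Y_{s(n)}$, for polynomially bounded $s$, is in $\mathsf{VP}_{\rm nb}$.

Under (a), induction gives $\mathsf{V\Sigma}_k=\mathsf{VP}_{\rm nb}$ for all $k$. The claim then follows from the proof of Theorem 1.1.

Under (b) or (c), we have both $\mathsf{VP}=\mathsf{VNP}$ and $\mathsf{PP}\subseteq\mathsf{P/poly}$:

- In case (b), the permanent is complete for $\mathsf{VNP}$ and for $\#\mathsf P$. On a 0/1 matrix, its constant-free circuit can be evaluated modulo a power of two with polynomially many bits.
- In case (c), we use Bürgisser's theorem [Bür00]: under GRH, $\mathsf{VP}=\mathsf{VNP}$ in characteristic zero implies $\#\mathsf P/\mathrm{poly}=\mathsf{FP}/\mathrm{poly}$.

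In both cases, the claim follows from Theorem 4.1 and Lemma 5.2.

The claim gives $\overline{\mathsf{VNP}}\subseteq\mathsf{VP}$. For the uniform bound, choose $f_s\in Y_s$ with $L(f_s)$ maximal. The maximum exists because the polynomials in $Y_s$ have bounded degree. By the claim, $L(f_s)\le p(s)$ for a polynomial $p$. Every $f$ with $\underline L(f)\le s$ lies in $Y_s$ after renaming variables, so $L(f)\le p(s)$. ∎

*Proof of Corollary 1.3.* If $\mathcal C=\mathsf{VNP}$, then $\mathsf{VP}=\mathsf{VNP}$. Theorem 1.2 then gives
$$\overline{\mathcal C}\subseteq\overline{\mathsf{VP}}=\mathsf{VP}=\mathcal C.$$
The last assertion follows from Theorem 1.2 and the inclusions $\mathsf{VP}\subseteq\mathsf{VNP}\subseteq\overline{\mathsf{VNP}}$. ∎

### 5.3 A border lower bound from the counting hierarchy

*Proof of Theorem 1.4.* Suppose that every multilinear family in $\mathsf{VNP}_{\rm nb}$ is in $\overline{\mathsf{VP}}$. We show that $\mathsf{CH}$ collapses. For a polynomial $h$, write $\operatorname{ML}(h)$ for the multilinear extension of its restriction to the Boolean cube.

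**Limits of sums have small border complexity.** For any choice of parameters $a_s$, the family $\operatorname{ML}(W_s(a_s,\cdot))$ is multilinear and lies in $\mathsf{VNP}_{\rm nb}$. Choose each $a_s$ to maximize its border complexity. By our assumption, there is a polynomial $p$ such that
$$\underline L\big(\operatorname{ML}(W_s(a,\cdot))\big)\le p(s)\quad\text{for all }a.$$
The map $\operatorname{ML}$ is linear, and the condition $\underline L\le p(s)$ is Zariski closed. Therefore
$$\underline L(\operatorname{ML}(h))\le p(s)\quad\text{for all }h\in Y_s.\tag{5}$$

**An admissible class.** Let $\mathcal C$ consist of the restrictions to Boolean inputs of families with polynomially bounded $\underline L$.

Property 1 holds because composition of polynomials is continuous. A circuit whose gates are limits of small circuits is itself a limit of small circuits.

For property 2, suppose that $\underline L(h(x,e))\le s$, where $s$ also bounds the number of variables. Then $\sum_e h(x,e)\in Y_s$. By (5), its restriction to the cube is in $\mathcal C$.

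So $\mathcal C$ is admissible. By Lemma 5.1, it contains the characteristic function of every language in $\mathsf{CH}$. By (5), the multilinear extensions of these functions lie in $\overline{\mathsf{VP}}$. Corollary 4.2 now gives
$$\mathsf{CH}\subseteq\mathsf C_{k_0}\mathsf P/\mathrm{poly}.\tag{6}$$

**Removing the advice.** Let $\mathcal L\in\mathsf C_j\mathsf P$. It is defined by majority quantifiers over strings $y_1,\dots,y_j$, followed by a polynomial-time predicate.

For a prefix $z$ of $y_i$, let $N_i(x,y_1,\dots,y_{i-1},z)$ be the number of completions of $z$ to $y_i$ for which the rest of the formula is true. These functions are the unique solution of the following relations.

- If $z$ is a proper prefix, then $N_i(\dots,z)=N_i(\dots,z0)+N_i(\dots,z1)$.
- If $z$ has full length and $i<j$, then $N_i(\dots,z)$ is $1$ or $0$ according to whether $N_{i+1}(\dots,z,\varnothing)$ exceeds half the number of strings $y_{i+1}$.
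- If $z$ has full length and $i=j$, then $N_j(\dots,z)$ is the value of the polynomial-time predicate.

The bits of each $N_i$ form a language in $\mathsf{CH}$. Pad all queries arising from inputs of length $n$ to a common length. By (6), these bits can be computed in $\mathsf C_{k_0}\mathsf P$ from advice of polynomial length.

To decide whether $x\in\mathcal L$, guess this advice. Check universally that the functions it defines satisfy the relations above, and accept according to $N_1(x,\varnothing)$. Correct advice exists, and any advice that passes the check defines the true functions. Thus
$$\mathcal L\in\mathsf{NP}^{\mathsf{NP}^{\mathsf C_{k_0}\mathsf P}}\subseteq\mathsf C_{k_0+2}\mathsf P.$$
Since $j$ was arbitrary, $\mathsf{CH}=\mathsf C_{k_0+2}\mathsf P$. ∎
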